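\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ca}{\mathcal A}
\newcommand{\cb}{\mathcal B}
\newcommand{\cs}{\mathcal S}
\newcommand{\cy}{\mathcal Y}
\newcommand{\zz}{\mathbf Z}
\newcommand{\qq}{\mathbf Q}
\newcommand{\rr}{\mathbf R}
\newcommand{\cc}{\mathbf C}
\newcommand{\pp}{\mathbf P}
\newcommand{\wt}{\widetilde}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Large fundamental groups and cohomology\\ with group ring coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Using hyperplane arrangements in the complex ball, we construct, for every $n\ge 4$, a smooth projective $n$-fold with large fundamental group whose cohomology with group ring coefficients is nonzero in degree $3$. Its universal cover contains no compact curve, yet has nonzero homology in degree $2n-3$.
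\end{abstract}

Let $X$ be a smooth connected complex variety of dimension $n$, with fundamental group $\pi$ and universal cover $\wt X$. Call a closed irreducible curve in $X$ \emph{small} if the fundamental group of its normalization has finite image in $\pi$. If there are no small curves, then $X$ has \emph{large fundamental group} (cf.~\cite{kollar}). For projective $X$ this means that $\wt X$ has no compact analytic subset of positive dimension.

The complement of an essential hyperplane arrangement in $\cc^n$ is a closed subvariety of a torus, so it has large fundamental group. Davis, Januszkiewicz, Leary and Okun \cite{djlo} proved that in this case $H^*(X;\zz\pi)$ is free abelian and vanishes outside degree $n$. Their theorem was extended to other arrangements in \cite{ds}. For projective $X$ we have $H^i(X;\zz\pi)=H_{2n-i}(\wt X)$. The Shafarevich Conjecture predicted that $\wt X$ is Stein when $\pi$ is large. By \cite{af}, the groups $H^i(X;\zz\pi)$ would then vanish for $i<n$. This is correct when $\pi$ is a complex linear group \cite{ekpr}. The conjecture was recently disproved, even for large fundamental groups \cite{o1,o2}. We show that the topological vanishing statement is false as well, and that in every dimension $n\ge4$ it already fails in degree $3$.

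\begin{theorem}\label{t:main}
Let $n\ge 4$ and let $S$ be a smooth connected projective variety (for instance, a point). There is a smooth projective $n$-fold $X$ with large fundamental group $\pi$ such that $H^{j+3}(X;\zz\pi)$ has a subgroup isomorphic to $H^j(S;\zz)$, for $0\le j\le n-3$.
\end{theorem}

\begin{corollary}\label{c:stein}
For this variety $H_{2n-3}(\wt X;\qq)\neq0$. Hence, $\wt X$ is not homotopy equivalent to any Stein manifold of dimension less than $2n-3$. For $n\ge5$ one can also arrange that $H^5(X;\zz\pi)$ has torsion of any given prime order.
\end{corollary}

\begin{proof}
Use Poincar\'e duality and \cite{af}. For the last assertion take $S$ with fundamental group $\zz/p$.
\end{proof}

The construction also gives affine examples.

\begin{corollary}\label{c:affine}
For each $n\ge 4$ there is a smooth affine $n$-fold $U$ with large fundamental group such that $H^*(U;\zz\pi_1(U))$ is nonzero both in degree $n$ and in some degree $\le 3$.
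\end{corollary}

Most of the work goes into the next result.

\begin{proposition}\label{p:main}
For each even $k\ge4$ there are a smooth projective variety $V$ of dimension $2k$ and a smooth connected subvariety $Z$ of dimension $k$ with the following properties.
\begin{enumerate}[\upshape (a)]
\item The image of $\pi_1(Z)$ in $\pi_1(V)$ has two ends.
\item There is a bounded family of closed subsets of $V$, of dimension $\le\frac32k-1$ and disjoint from $Z$, such that every small curve lies in one of them.
\end{enumerate}
\end{proposition}

We will use the Lefschetz Theorem in the following form \cite[Part~II, \S1.2]{gm}: if $W$ is smooth, connected and quasi-projective and $D$ is a general hypersurface section, then $(W,D)$ is $(\dim W-1)$-connected. We also need a standard observation.

\begin{lemma}\label{l:cut}
Consider a bounded family of closed subsets of dimension $\le c$ in a projective variety. The intersection of $c$ general hypersurfaces, chosen in turn and of sufficiently large degrees, meets every member in a finite set.
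\end{lemma}

\begin{proof}
Containing a given irreducible variety of positive dimension imposes at least $e+1$ conditions on forms of degree $e$. If $e+1$ exceeds the dimension of the parameter space, then a general form vanishes on no positive-dimensional component of any member. Now iterate.
\end{proof}

Put $d=2k$ and let $B\subset\cc^d$ be the ball $|z|^2<\sqrt2$, with its complex hyperbolic metric of curvature $\le-1$. A \emph{hyperplane} is a nonempty intersection of $B$ with an affine complex hyperplane. A \emph{flat} of an arrangement $\cs$ is a nonempty intersection of members of $\cs$, or $B$ itself. Write $\cs_F$ for the set of members which contain the flat $F$, and $B-\cs$ for the complement of the union. We often use the following fact without comment. If an affinely convex open set meets $F$ and meets no hyperplane outside $\cs_F$, then its intersection with $B-\cs$ is homotopy equivalent, by inclusion, to $B-\cs_F$.

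The \emph{Hopf loop} of $F$ is an orbit of the circle of scalars acting in the normal directions. It is central in $\pi_1(B-\cs_F)$. The Hopf loop of a hyperplane is its \emph{meridian}. A \emph{pencil} $P$ is a set of hyperplanes containing a flat of codimension $2$, its \emph{axis}. Let $z_P$ be the Hopf loop of the axis, and let $G(P)$ be the quotient of $\pi_1(B-P)$ by $z_P^2$ and the squares of the meridians. Put $G(P)=\zz/2$ if $|P|=1$ and $G(\emptyset)=1$.

Choose rational numbers $t_1<\dots<t_{k+2}$ so that the Jacobian of the double cover $\Sigma\to\pp^1$ branched at these points has endomorphism ring $\zz$. This holds for the generic hyperelliptic curve, hence for some rational specialization \cite{masser}. Write $\cc^d=(\cc^2)^k$, with coordinates $(a_i,b_i)$. The \emph{main} hyperplanes are
\[
H_{i,s}=\{b_i=t_sa_i\},\qquad 1\le i\le k,\quad 1\le s\le k+2 .
\]
They form an arrangement $\ca_0$, which consists of $k$ pencils $P_i$ with axes $F_i$. Each group $G(P_i)/\langle z_{P_i}\rangle$ is
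\[
\Delta=\langle x_1,\dots,x_{k+2}\mid x_s^2,\ x_1\cdots x_{k+2}\rangle .
\]
Its subgroup $\pi_1(\Sigma)$ of index $2$ is generated by the elements $e_s=x_sx_{s+1}$, $1\le s\le k$, and these form a basis of $H_1(\Sigma)$.

A real chamber of $\ca_0$ is a product of $k$ plane sectors. A \emph{corner} of the chamber is a choice of one wall of each sector. It determines a face of the chamber and a flat of codimension $k$. Fix the following pairs of corners, the two corners of a pair belonging to the same chamber.
\begin{enumerate}[(A)]
\item For each $i,s\le k$ with $s\neq i$, a pair which differs only in the $i$th factor, where the two walls are $H_{i,s}$ and $H_{i,s+1}$.
\item For each $i\ge2$, a pair which differs only in the first and $i$th factors, where the walls are $H_{1,1},H_{1,2}$ and $H_{i,i},H_{i,i+1}$.
\end{enumerate}

We join the corners of each pair by a chain of further hyperplanes. A \emph{cap} is a set $N=\{z\in B\mid \re\langle z,\xi\rangle>c\}$, with $\xi$ a real unit vector and $c>0$. For each pair choose caps $N_1,\dots,N_m$, $m\ge3$, as follows.
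\begin{itemize}
\item The vector $\xi_1$ points into the open face of the first corner, and the closure of $N_1$ meets only the $k$ main hyperplanes containing this face. The same holds for $N_m$ and the second corner.
\item The closures of the other caps miss all main hyperplanes, and their real points lie in the chamber.
\item The boundaries of consecutive caps cross at a real point of $B$. Any other two caps, from the same chain or not, have disjoint closures.
\end{itemize}
To get them, first choose the end caps. Join these by disjoint smooth arcs in the real boundary sphere, inside the appropriate chambers, and place much smaller caps along the arcs.

For small $\eta>0$ put
\[
N_j^-=\{\re\langle z,\xi_j\rangle\ge c_j+\eta\},\qquad A_j=\{\langle z,\xi_j\rangle=c_j+2\eta\}.
\]
Let $E_0$ and $E_{m+1}$ be the flats of the two corners. Choose points $p_0\in E_0\cap A_1$, $p_j\in A_j\cap A_{j+1}$ and $p_m\in A_m\cap E_{m+1}$. For $1\le j\le m$ let $E_j$ be a general $k$-dimensional affine subspace of $A_j$ through $p_{j-1}$ and $p_j$. Then $E_j$ and $E_{j+1}$ meet transversally at $p_j$, for $0\le j\le m$. For $1\le j\le m$ choose $k/2$ pencils of four hyperplanes each, whose axes meet transversally in $E_j$. We take these \emph{auxiliary} hyperplanes very close to $A_j$, so that they lie in $N_j^-$. After a small perturbation they are defined over $K=\qq(\sqrt2,\sqrt{-1})$.

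Let $\ca$ be the arrangement of all main and auxiliary hyperplanes. It is a disjoint union of pencils, and near any point it is a product of subsets of these pencils. If a flat lies in an auxiliary hyperplane, then it contains one of the points $p_j$.

Suppose each member of an arrangement $\cs$ has been assigned a \emph{type} in $\ca$. Let $B_i(\cs)$ be the double cover of $B$ branched along the members with type in $P_i$. Restrict the fiber product of these $k$ covers to $B-\cs$ and divide by the diagonal involution. Call the resulting cover $M(\cs)$. It corresponds to the inverse image of the diagonal under the monodromy $\varepsilon:\pi_1(B-\cs)\to(\zz/2)^k$. An \emph{axis} of $\cs$ is an intersection of two members whose types belong to the same pencil. We shall kill the following loops.
\begin{enumerate}[(R1)]
\item In $M(\cs)$: all lifts of squares of meridians and of squares of Hopf loops of axes.
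\item In $M(\ca)$, for each chain: the lifts of the Hopf loops of $p_0$ and $p_m$, and the lifts of the Hopf loops of $p_1,\dots,p_{m-1}$ to one chosen sheet over $N_2\cup\dots\cup N_{m-1}$.
\end{enumerate}
The quotient of $\pi_1(M(\ca_0))$ by (R1) is a subgroup $Q$ of $\prod G(P_i)$. Modulo the finite central subgroup generated by the $z_{P_i}$, it is $\overline Q=\pi_1(\Sigma)^k\rtimes\zz/2\subset\Delta^k$.

\begin{lemma}\label{l:model}
There is a class $\chi=(\chi_1,\dots,\chi_k)\in H^1(\Sigma^k;\zz)$, with $\chi_i=\pm e_i^*$, for which the following holds. Put $D_\infty=\overline Q/\ker\chi$, an infinite dihedral group, and let $\Pi$ be the quotient of $\pi_1(M(\ca))$ by {\upshape (R1)} and {\upshape (R2)}.
\begin{enumerate}[\upshape (a)]
\item The image of $Q$ in $\Pi$, modulo the $z_{P_i}$, is a quotient of $D_\infty$.
\item The map $Q\to D_\infty$ extends to $\Pi$.
\end{enumerate}
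\end{lemma}

\begin{proof}
(a) The convex set $B'=B-\bigcup N_j^-$ meets only main hyperplanes. We represent $Q$ by loops over $B'$. Fix a chain and let $g_j$ be the Hopf loop of $E_j$. The Hopf loop of $p_j$ is $g_jg_{j+1}$.

For $1\le j<m$, the cap $N_j$ is the union of the convex sets $N_j\cap N_{j+1}$ and $N_j-N_{j+1}^-$. These carry the local fundamental groups at $p_j$ and $p_{j-1}$, and their intersection carries that of $E_j$. So $g_j$ is central in $\pi_1(N_j-\ca)$. By symmetry this also holds for $j=m$.

Choose real points $q_j\in N_j\cap N_{j+1}\cap B'$ and join consecutive ones by segments. This gives a path in $B'$ inside the real chamber. Lift it to the chosen sheet. Along the lifted path, (R2) gives $g_0=g_1^{-1}=g_2=\dots=g_{m+1}^{\pm1}$. The loops $g_0$ and $g_{m+1}$ can be taken in $B'$. They are involutions in $Q$, namely the products of the meridians of the two corners.

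Thus the element $g_0g_{m+1}$ of $Q$ dies in $\Pi$. In $\Delta^k$ its $i$th coordinate is trivial if the corners have the same $i$th wall. It is conjugate to $e_s^{\pm1}$ if their $i$th walls are $H_{i,s}$ and $H_{i,s+1}$. Since $\overline Q$ maps onto each factor $\Delta$, the chains (A) reduce the $i$th copy of $\pi_1(\Sigma)$ to the infinite cyclic group generated by $e_i$. The chains (B) identify these $k$ cyclic groups. So the normal closure of all these elements in $\overline Q$ is $\ker\chi$, with $\chi$ of the stated form.

(b) Consider the principal $D_\infty$-bundle on $M(\ca_0)$ defined by $Q\to D_\infty$. For each chain let $\widehat N\subset M(\ca_0)$ be the union of the chosen sheet and the full inverse images of $N_1$ and $N_m$. The holonomy on $\widehat N$ is generated by the images of $g_0$ and $g_{m+1}$, which are the same involution. This involution defines an automorphism $\sigma$ of the bundle over $\widehat N$.

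For each $j$ pick one auxiliary hyperplane $\{\langle z,\xi\rangle=c\}$ through $E_j$, with $(\xi,c)$ close to $(\xi_j,c_j+2\eta)$. It bounds the real hypersurface $\{\langle z,\xi\rangle-c\in\rr_{\ge0}\}$, which lies in $N_j$. Take the full inverse image of this hypersurface if $j=1$ or $m$, and its lift to the chosen sheet otherwise. Over $M(\ca)$, cut the bundle along these hypersurfaces and reglue by $\sigma$.

Nothing changes over $B'$. The holonomy around an auxiliary hyperplane or axis is $1$ or $\sigma$, so (R1) is satisfied. Each loop in (R2) has holonomy $\sigma^2=1$.
\end{proof}

Fix a closed ball $B_0\subset B$ about the origin. Take it so large that its interior contains all the $p_j$ and the finitely many homotopies used in (a).

Next we place $\ca$ in a compact ball quotient. Let $\mathcal O$ be the ring of integers of $K$ and let
\[
h=|z_1|^2+\dots+|z_d|^2-\sqrt2\,|z_0|^2 .
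\]
This form is definite at the other infinite place of $K$. So it is anisotropic over $K$, and $U(h,\mathcal O)$ acts properly and cocompactly on $B$. Each $H\in\ca$ is orthogonal to a vector $v_H\in\mathcal O^{d+1}$. We choose those of the main hyperplanes equivariantly for the symmetric group $S_k$, which permutes the factors of $(\cc^2)^k$. Let $\Gamma(N)$ be the principal congruence subgroup of level $N\in\zz$. It acts freely on $B$ for large $N$. Put $\cb=\Gamma(N)\ca$, and give $\gamma H$ the type $H$.

\begin{lemma}\label{l:sparse}
Given $R$, the following holds for all large $N$. Types are well defined, and a member $\gamma H$ of $\cb$ determines the vector $\gamma v_H$. Any set of members of $\cb$ which meet a common closed ball of radius $R$ is carried onto a subset of $\ca$ by an isometry preserving types. In particular, their types are distinct.
\end{lemma}

\begin{proof}
Suppose $\gamma H$ and $\gamma'H'$ meet such a ball. Then $h(\gamma v_H,\gamma'v_{H'})$ is bounded in terms of $R$ at the indefinite place. It is bounded by the Cauchy--Schwarz inequality at the definite place. It is congruent to $h(v_H,v_{H'})$ modulo $N$, and so is equal to it when $N$ is large. Since $h$ is anisotropic, two families of $K$-vectors with the same Gram matrix satisfy the same linear relations. Now apply Witt's Theorem.
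\end{proof}

The constant $R$ will be specified in the proof of Lemma~\ref{l:inject}; it depends only on $\ca$ and $B_0$. It exceeds twice the diameter of $B_0$. Consequently, only the members of $\ca$ meet $B_0$, and $B_0$ embeds in $\Gamma(N)\backslash B$.

The members of $\cb$ of a given type project to a smooth totally geodesic divisor in $\Gamma(N)\backslash B$. We use the following theorem of Stover and Toledo \cite{st}. \emph{Given a smooth totally geodesic divisor in the quotient of $B$ by a torsion-free cocompact congruence lattice of simple type, there is a finite unramified cover which admits a double cover branched exactly along the inverse image of the divisor.} The lattice $\Gamma(N)$ is of this kind. Apply the theorem to each type in $P_1$, pass to a common cover, and add the monodromies. We get a subgroup $\Gamma$ of finite index and a double cover of $Y=\Gamma\backslash B$ whose pullback to $B$ is $B_1(\cb)$.

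We may assume that $S_k$ normalizes $\Gamma$. The translates of the double cover under the stabilizer $S_{k-1}$ of $1$ differ from it by characters of $\Gamma$. So, after shrinking $\Gamma$ again, we may assume they are all isomorphic to it. Lift $S_{k-1}$ to the double cover so that it fixes a point outside the ramification locus, lying over a fixed point in $B$. Then $\Gamma\rtimes S_{k-1}$ acts on $B_1(\cb)$. By inducing, we get an action of $\Gamma^+=\Gamma\rtimes S_k$ on $\coprod_i B_i(\cb)$. Fixed sets in $B$ are connected, so this action has the following property:
\begin{equation}\label{e:fixed}
\parbox{0.8\textwidth}{if a conjugate $\tau$ of a transposition fixes the index $l$, then $\tau$ is the identity on the part of $B_l(\cb)$ over its fixed set in $B$.}
\end{equation}

Call an axis $F$ of a subarrangement $\cs\subset\cb$ \emph{full} if it lies on members of all $k+2$ types in some $P_i$. The vectors of these members determine a projection to $\pp^1$ from a punctured neighborhood of $F$. Over this neighborhood, the projection lifts in exactly two ways to a map from $B_i(\cs)$ to $\Sigma$. We call these lifts the two \emph{signs} of $F$.

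In $\cb$, call the axes $\gamma F_1$, $\gamma\in\Gamma^+$, \emph{marked}, and call $\gamma F_1$ and $\gamma F_2$ \emph{linked}. Two linked axes are interchanged by $\tau=\gamma(12)\gamma^{-1}$. This element fixes their intersection and so depends only on the pair, since $\Gamma$ acts freely. It gives a correspondence between their signs.

\begin{lemma}\label{l:link}
On the marked axes through any given point, being equal or linked is an equivalence relation. In each class one can choose signs which correspond in pairs.
\end{lemma}

\begin{proof}
Let $F,F',F''$ be three such axes; they come from three different pencils $P_i$. Suppose $\tau$ links $F$ to $F'$ and $\tau'$ links $F'$ to $F''$. The axis $\tau F''$ meets $F''$ and comes from the same pencil, so it equals $F''$. Hence $\tau\tau'\tau$ links $F$ to $F''$. By \eqref{e:fixed}, $\tau$ fixes the signs of $F''$. So the three correspondences are compatible.
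\end{proof}

The axes $F_1,\dots,F_k$ are pairwise linked. Identify $B_i(\ca)$ with $B_i(\cb)$ over $B_0$, and from now on use corresponding signs of the $F_i$ to regard the $\chi_i$ as classes in $H^1(\Sigma)$.

We want to impose (R2) on all $\Gamma$-translates of $\ca$ at once and show that the local groups do not collapse. For the proof it helps to impose some extra relations along the marked axes. A \emph{diagram} consists of the following data.
\begin{itemize}
\item A finite arrangement $\cs\subset\cb$.
\item A set of marked full axes of $\cs$, some intersecting pairs of which are linked by a correspondence of signs, so that the conclusion of Lemma~\ref{l:link} holds.
\item A set of \emph{cores} $\gamma B_0$, with $\gamma\in\Gamma$ and $\gamma\ca\subset\cs$. Over a core the covers $B_i(\cs)$ are identified with the covers $B_i(\ca)$ over $B_0$. The axes $\gamma F_i$ are required to be marked and pairwise linked, with the same correspondence of signs as the $F_i$.
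\end{itemize}
Let $\Pi(\cs)$ be the space obtained from $M(\cs)$ by attaching $2$-cells along the loops (R1), along the loops (R2) over each core, and along the following loops.
\begin{enumerate}[(R1)]\setcounter{enumi}{2}
\item Take a nonempty set of pairwise linked marked axes with a common point, coming from the pencils $P_i$, $i\in I$. Near a general point of their intersection, corresponding signs give a map from the fiber product of the $k$ double covers to $\Sigma^I$. Kill the images in $M(\cs)$ of all loops there on which $\sum_{i\in I}\chi_i$ vanishes.
\end{enumerate}
For a flat $F$, regard $\cs_F$ as a diagram with the inherited marks and no cores. The inclusion of a neighborhood of a general point of $F$ gives a map $\Pi(\cs_F)\to\Pi(\cs)$. These spaces may be disconnected.

\begin{lemma}\label{l:inject}
For every diagram $\cs$ and every flat $F$ of positive dimension, the map $\Pi(\cs_F)\to\Pi(\cs)$ is injective on the fundamental group of each component.
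\end{lemma}

\begin{proof}
We first treat diagrams which are isometric to subsets of $\ca$, and then reduce to these.

\emph{Case 1: $\cs$ is isometric to a subset of $\ca$ and has no core.} Forgetting hyperplanes gives a map
\[
\pi_1(B-\cs)\to G=\prod_P G(P\cap\cs),
\]
where $P$ runs over the pencils of $\ca$. The monodromy $\varepsilon$ factors through $G$. The analogous group $G_F$ for $\cs_F$ embeds in $G$: in each factor it is the whole group, or is generated by one meridian, or is trivial.

All the marked axes have a common point. Fix a base point in $M(\cs)$. For each marked pencil take the inverse image of $\pi_1(\Sigma)$ in $G(P_i)$, and form the product of these groups. Let $J$ be the subgroup of this product on which $\sum_{i\in I}\chi_i$ vanishes for every linking class $I$. An element of $G$ with diagonal monodromy changes all the $\chi_i$ by the same sign, and so normalizes $J$. All the loops (R3) in this component map into $J$. Moreover, $J\cap G_F$ is exactly the subgroup killed by (R3) in $\Pi(\cs_F)$. The assertion follows.

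\emph{Case 2: $\cs$ is isometric to a subset of $\ca$ and has a core.} Then we may assume $\cs=\ca$, with core $B_0$.

Suppose $F$ lies only on main hyperplanes. The fundamental group of a component of $\Pi(\cs_F)$ is then $1$, $\zz/2$, $\zz$ or $D_\infty$. The homomorphism of Lemma~\ref{l:model}(b) kills (R3) and is injective on this group.

Suppose $F$ lies on an auxiliary hyperplane. Then it lies in no marked axis. Map $\pi_1(B-\ca)$ to
\[
G'=(\zz/2)^k\times\prod_{P\text{ auxiliary}}G(P),
\]
by $\varepsilon$ and by forgetting hyperplanes. The group $G_F$ embeds in $G'$. Let $u=(1,\dots,1)\in(\zz/2)^k$. For each auxiliary flat $E_j$ let $g_j\in G'$ be the product of the $k/2$ elements $z_P$ belonging to $E_j$. The elements $ug_j$, taken over all chains, generate a central subgroup $J'$, and all three kinds of relations hold in $G'/J'$. A nontrivial element of $J'$ is a product of at least two distinct elements among $u$ and the $g_j$. Such a product can lie in $G_F$ only if $F$ lies in two of the flats $E_0,\dots,E_{m+1}$ of one chain, that is, only if $F$ is a point. So $G_F$ embeds in $G'/J'$.

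\emph{The general case.} We begin by fixing some constants. For a unit speed geodesic $c:\rr\to B$, let $c(\lambda(x))$ be the point of $c$ nearest to $x$. Since $B$ is CAT$(-1)$, there is a constant $\delta$ such that, whenever $\lambda(x)+1\le\lambda(y)$,
\begin{gather}
[x,y]\text{ passes within $\delta$ of $c(t)$ for all }t\in[\lambda(x),\lambda(y)],\label{e:thin}\\
d(x,y)\ge d(x,c)+\lambda(y)-\lambda(x)-\delta.\label{e:dist}
\end{gather}

There is a constant $L>\operatorname{diam}B_0$, depending only on $\ca$ and $B_0$, with the following property.
\begin{quote}
$(*)$ Suppose a set of hyperplanes is isometric to a subset of $\ca$, and each of them meets both $\{\lambda\le t-L\}$ and $\{\lambda\ge t+L\}$. Then they meet in a flat of positive dimension. After an isometry of $B$, this flat contains the origin, and the two sets lie in $\{\re z_1\le-1\}$ and $\{\re z_1\ge1\}$, respectively.
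\end{quote}
To see this, let $c$ be the real $z_1$-axis and $c(t)$ the origin. As $L\to\infty$ the two sets shrink to the endpoints of $c$. So, along a subsequence, the normal vectors of the hyperplanes converge to vectors which have the same Gram matrix and are orthogonal to the complex geodesic containing $c$. Both before and after the limit, the linear relations among the vectors are given by the kernel of the Gram matrix. Hence the intersections of the hyperplanes converge to a flat containing that complex geodesic. For large $L$, an isometry close to the identity moves a point of the intersection to the origin. This proves $(*)$.

Put
\[
\nu=|\ca|+1,\qquad \ell=(4\nu+3)L+\delta+1,\qquad R=2\ell+2\delta+2+\operatorname{diam}B_0 .
\]
We argue by induction on $|\cs|$. Call the hyperplanes and cores of $\cs$ its \emph{objects}; they are geodesically convex. Fix a point $o\in B$. Let $O_0$ be an object at maximal distance $\rho$ from $o$. If $\rho\le R$, then Lemma~\ref{l:sparse} puts us in Case 1 or 2. Suppose $\rho>R$. Let $c$ be the geodesic with $c(\rho)=o$ and with $c(0)$ the point of $O_0$ nearest to $o$. By \eqref{e:thin}, $\lambda\le\delta+1$ on $O_0$.

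Suppose an object $O$ meets $\{\lambda\le\ell\}$. It contains a point $y$ with $d(o,y)\le\rho$. If $\lambda(y)\le\ell+1$, then \eqref{e:dist} gives $d(y,c)\le\lambda(y)+\delta$. If $\lambda(y)>\ell+1$, then $O$ passes within $\delta$ of $c(\ell)$, by \eqref{e:thin}. In either case $O$ comes within $2\ell+2\delta+2$ of $c(0)$. By Lemma~\ref{l:sparse}, the objects meeting $\{\lambda\le\ell\}$ consist of an isometric copy of a subset of $\ca$ and at most one core.

There are at most $\nu$ such objects, and their images under $\lambda$ are intervals. So we can choose $t\in[L+\delta+1,\ell-L]$ at distance greater than $L$ from all the endpoints of these intervals. Every object then lies in $\{\lambda\le t-L\}$, or lies in $\{\lambda\ge t+L\}$, or is a hyperplane meeting both sets. Apply $(*)$ to the hyperplanes of the last kind, and let $F'$ be their intersection. In the coordinates provided by $(*)$ put
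\[
U^+=\{\re z_1>-\tfrac12\},\qquad U^-=\{\re z_1<\tfrac12\}.
\]
The slab $U^+\cap U^-$ meets $F'$. It meets no core and no hyperplane outside $\cs_{F'}$.

Let $\cs^\pm$ be the set of hyperplanes which meet $U^\pm$. The inclusion $U^\pm-\cs\to B-\cs^\pm$ is a homotopy equivalence, and every flat of $\cs^\pm$ meets $U^\pm$. So the covers, marks, links and cores over $U^\pm$ make $\cs^\pm$ into a diagram. Each of the relations for $\cs$ can be placed over $U^+$ or over $U^-$. Thus, on fundamental groupoids,
\begin{equation}\label{e:split}
\Pi(\cs)=\Pi(\cs^+)\cup_{\Pi(\cs_{F'})}\Pi(\cs^-).
\end{equation}

The diagram $\cs^-$ falls under Case 1 or 2. Also, $|\cs^+|<|\cs|$. This is clear if $O_0$ is a hyperplane. If $O_0$ is a core, then its hyperplanes have no common point, so one of them misses $U^+$. Therefore the lemma holds for both $\cs^+$ and $\cs^-$. Applied to $F'$, it shows that \eqref{e:split} is a graph of groups with injective edge maps. Hence the vertex groups inject. Every flat of $\cs$ meets $U^+$ or $U^-$, and the induction is complete.
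\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:main}]
We first construct an orbifold $\cy$. Blow up the images in $Y$ of all the axes of $\cb$. Locally this is a product of blow-ups of $\cc^2$ at the origin and a trivial factor. So the total transform of the arrangement has simple normal crossings, and the fibers over $Y$ have dimension $\le k$. Give every component of the total transform orbifold multiplicity $2$.

The fiber over the image of $p_j$ is a product of projective lines, one for each auxiliary pencil through $p_j$. It is also a transverse intersection of components of the total transform. If we blow it up, the meridian of the new divisor is the Hopf loop of $p_j$. Do this for $j=0$ and $j=m$, giving the new divisors multiplicity $1$. Then pass to the finite orbifold cover which extends $\Gamma\backslash M(\cb)$. This cover is trivial near the remaining points $p_j$. Perform the same blow-up at each of them, again with multiplicity $1$, but only in the chosen sheet.

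The result is a smooth effective orbifold $\cy$ with projective underlying space. Put $\pi=\pi_1^{\mathrm{orb}}(\cy)$. The kernel of $\pi\to\Gamma$ is the quotient of $\pi_1(M(\cb))$ by (R1) and the $\Gamma$-translates of (R2). We claim that
\begin{equation}\label{e:survive}
\parbox{0.8\textwidth}{if $F$ is a flat of $\ca$ of positive dimension, then a loop near $F$ over $B_0$ which is nontrivial in $\Pi(\ca_F)$ is nontrivial in $\pi$.}
\end{equation}
Indeed, a null-homotopy lies over a compact subset of $B$ and uses finitely many translates of (R2). Take the corresponding balls $\gamma B_0$, together with $B_0$, as cores. Let $\Omega$ be a ball containing them and the null-homotopy. Mark those marked axes of $\cb$ which meet $\Omega$. Let $\Omega'\supset\Omega$ be a ball meeting every nonempty intersection of these axes, and let $\cs$ consist of the members of $\cb$ which meet $\Omega'$. Over $\Omega'$ the covers for $\cs$ and $\cb$ agree, and this makes $\cs$ into a diagram. The loop is trivial in $\Pi(\cs)$, so \eqref{e:survive} follows from Lemma~\ref{l:inject}.

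Apply \eqref{e:survive} to $F_1$. It shows that $Q$ has infinite image in $\pi$. Proper quotients of $D_\infty$ are finite. So, by Lemma~\ref{l:model}(a), this image is an extension of $D_\infty$ by a finite central subgroup.

Apply \eqref{e:survive} to the axis of an auxiliary pencil $P$. It shows that $G(P)$ injects into $\pi$, in each sheet. Consider the local fundamental group at a point over $p_j$, before (R2) is imposed. It has $G(P)$ as a direct factor for each auxiliary pencil $P$ through $p_j$. The kernel of its map to $\pi$ meets this factor trivially and so commutes with it. Hence the kernel projects trivially to the centerless group $G(P)/\langle z_P\rangle=\zz^2\rtimes\{\pm1\}$.

Next we replace $\cy$ by a manifold (cf.~\cite{kv}). Let $T$ be its tangent bundle, and for $a>2k$ let $W$ be the projective variety underlying the bundle $\pp(T^{\oplus a}\oplus\cc^a)$. Let $W^\circ$ be the smooth open subset where the isotropy is trivial. Its complement has codimension at least $a$, and $\pi_1(W^\circ)=\pi$. Let $V\subset W$ be a general complete intersection of dimension $2k$ and of large degrees. Then $V$ lies in $W^\circ$ and is smooth, and $\pi_1(V)=\pi$ by the Lefschetz Theorem. By Lemma~\ref{l:cut}, $V\to\cy$ is finite.

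The fiber of $\cy$ over the image of the origin is a smooth connected suborbifold of codimension $k$. Modulo its generic isotropy group, it is $\Sigma^k/\{\pm1\}$. Let $Z$ be its inverse image in $V$. By Bertini's Theorem, $Z$ is smooth and connected. The image of $\pi_1(Z)$ in $\pi$ lies in that of $Q$.

We now locate the small curves. A curve which is not contracted in $Y$ is not small, since $B$ contains no compact curve.

Suppose a curve lies in $Z$. A finite unramified cover $C$ of its normalization has a nonconstant map to $\Sigma^k$. The Jacobian of $\Sigma$ has endomorphism ring $\zz$, so the image of $H_1(C;\qq)$ is $H_1(\Sigma;\qq)\otimes A$ for some nonzero subspace $A\subset\qq^k$. The classes $\chi_i$ are linearly independent, so $\chi$ does not vanish on this image. Hence the curve is not small. In particular, the image of $\pi_1(Z)$ is an infinite subgroup of a two-ended group. This proves (a).

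Suppose a curve lies over one of the divisors created at a point $p_j$. This divisor is a projective bundle, of total dimension $2k-1$, over a product of at least $k/2$ lines. Each line has four orbifold points of order $2$ and orbifold group $\zz^2\rtimes\{\pm1\}$. If the curve maps nontrivially to one of these lines, then its fundamental group has infinite image in this group and therefore, as shown above, in $\pi$. So a small curve lies over a fiber of the bundle. Such a fiber has dimension $\le\frac32k-1$.

All the remaining connected components of fibers of $V\to Y$ have dimension $\le k$ and are disjoint from $Z$. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take $V$ and $Z$ from Proposition~\ref{p:main}, with $k=2n$, and put $\pi=\pi_1(V)$. Embed $S$ in $\pp^r$ and let $W$ be the blow-up of $V\times\pp^r$ along $Z\times S$. Then $\pi_1(W)=\pi$.

A small curve in $W$ maps to a point or to a small curve in $V$. The fibers of $W\to V$ have dimension $\le k+r-1$. So every small curve in $W$ lies in a member of a bounded family of closed subsets of dimension at most
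\[
\tfrac32k-1+r<\dim W-n .
\]
Let $X\subset W$ be a general complete intersection of dimension $n$ and of large degrees. By the Lefschetz Theorem, $\pi_1(X)=\pi$ and $H^i(W;\zz\pi)\to H^i(X;\zz\pi)$ is injective for $i\le n$. By Lemma~\ref{l:cut}, $X$ contains no small curve.

The group $H^1(Z;\zz\pi)$ is the first compactly supported cohomology group of the inverse image of $Z$ in $\wt V$. A component of this inverse image has two ends. Evaluation on a proper line joining them is a surjection onto $\zz$. So $\zz$ is a direct summand of $H^1(Z;\zz\pi)$. The K\"unneth Formula and the blow-up formula now give injections
\[
H^j(S;\zz)\hookrightarrow H^{j+1}(Z\times S;\zz\pi)\hookrightarrow H^{j+3}(W;\zz\pi).
\]
For $j+3\le n$, the last group injects into $H^{j+3}(X;\zz\pi)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:affine}]
Keep the notation of the last proof. Before choosing $X$, choose a general very ample divisor $D\subset W$. Put $U=X-D$ and $\pi'=\pi_1(U)=\pi_1(W-D)$. The closure of a small curve in $U$ would be small in $X$, so $U$ has large fundamental group.

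Since $W-D$ is affine, the fundamental group of the normal circle bundle of $D$ maps onto $\pi'$. So the meridian of $D$ is central in $\pi'$. It has finite order, because $D$ meets a rational curve in $W$ transversally. Hence $\pi'\to\pi$ has finite kernel, and $\qq\pi$ is a direct summand of $\qq\pi'$.

Let $i\le3$ be the least degree with $H^i(X;\qq\pi)\ne0$. By the Lefschetz Theorem, $H^{i-2}(X\cap D;\qq\pi)=0$. The Gysin sequence then gives $H^i(U;\qq\pi)\neq0$, and therefore $H^i(U;\zz\pi')\ne0$.

For large degrees $X$ has a nonzero holomorphic $n$-form, so $H^n(U;\qq)\neq0$. Since $U$ has the homotopy type of a finite $n$-complex, $H^n(U;\zz\pi')$ maps onto $H^n(U;\zz)$ and is nonzero.
\end{proof}

\begin{remark}
The fundamental group of a projective manifold has at most one end \cite{abr}. So, when $\pi$ is infinite, $H^i(X;\zz\pi)$ vanishes for $i=0,1$. The argument above does not decide whether largeness forces $H^2(X;\zz\pi)=0$ for $n\ge3$. In particular, it leaves the case of threefolds open.

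Several of the ideas have precedents. Toledo \cite{toledo} used totally geodesic divisors in arithmetic manifolds to produce nonlinear fundamental groups of projective varieties. Bogomolov and Katzarkov \cite{bk} proposed attacking the Shafarevich Conjecture by imposing relations at degenerate fibers. The principle behind Lemma~\ref{l:inject}, that widely separated relations in a negatively curved space do not interact, is that of geometric small cancellation theory (cf.~\cite{dgo}). The first counterexamples to the Shafarevich Conjecture are those of \cite{o1,o2}. Our proof does not rely on them, and we claim no priority for the general method. What Theorem~\ref{t:main} adds is an obstruction which depends only on the homotopy type of $\wt X$ and which occurs in real codimension $3$ in every dimension $n\ge4$.
\end{remark}

\end{document}
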